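# Talagrand's ultimate matching conjecture in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Talagrand's ultimate matching conjecture for every pair of finite exponents, and we determine the order of the best constant. It grows like $(\log\alpha)^{1/4}$, where $\alpha$ is the larger exponent. Consequently no single constant works for all exponents. At the endpoint $(2,\infty)$ the conjecture fails, by a factor of order exactly $(\log\log\log N)^{1/4}$.

## 1. Introduction

Let $X_1,\dots,X_N$ be independent uniform points of $[0,1]^2$. Let $Y_1,\dots,Y_N$ be either a second, independent such sample, or deterministic *evenly spread* points. The latter means that their empirical measure can be transported to Lebesgue measure moving no mass further than $10/\sqrt N$. Put $n=\log N$. A permutation $\pi$ has normalized displacements
$$D_i=(D_i^1,D_i^2)=\sqrt{N/n}\,(Y_{\pi(i)}-X_i).$$
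We regard $D$ as a random vector by choosing $i$ uniformly. Write
$$\|Z\|_{\psi_a}=\inf\{L:\ \mathbb E\exp((|Z|/L)^a)\le2\},\qquad \|Z\|_{\psi_\infty}=\|Z\|_\infty .$$

### Previous results

The following hold with high probability.

* The minimum of $\|D\|_1$ is of order $1$ (Ajtai–Komlós–Tusnády [1]).
* The minimum of $\|D\|_\infty$ is of order $n^{1/4}$ (Leighton–Shor [9]).
* Some matching has $\|D\|_{\psi_2}\le C$ (Talagrand–Yukich [14]).
* Some matching has $\|D^1\|_1+\|D^2\|_\infty\le C$ (Shor [10]). Talagrand [11] improved $\|D^1\|_1$ to $\|D^1\|_{\psi_b}$ for $b<1/2$.

The leading constant for the optimal $\|D\|_p$ was identified for $p=2$ in [2]. This was recently done for all finite $p$ on the torus [3], and for $p=\infty$ [5]. These results optimize one fixed norm at a time.

Talagrand's *ultimate matching conjecture* [13, Chapter 17] asserts that if $1/\alpha_1+1/\alpha_2=1/2$, then with high probability some matching satisfies
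$$\sum_{i\le N}\exp\big((|D_i^j|/L)^{\alpha_j}\big)\le 2N\qquad(j=1,2).$$
In its strong reading, $L$ is universal and $(2,\infty)$ is included as a limiting case. In its weak reading, $L$ may depend on the exponents. To my knowledge, no case was known under either reading.

### New results

For $\alpha\in[4,\infty]$ define $\alpha^*\in[2,4]$ by $1/\alpha+1/\alpha^*=1/2$, and let
$$L_N(\alpha)=\min_\pi\max\{\|D^1\|_{\psi_{\alpha^*}},\ \|D^2\|_{\psi_\alpha}\}.$$
By symmetry this covers all pairs of exponents.

**Theorem 1.** *There are universal constants $c,C>0$ such that, with probability tending to $1$, simultaneously for all $\alpha\in[4,\infty]$,*
$$c\,\big(\log\min\{\alpha,\log\log N\}\big)^{1/4}\le L_N(\alpha)\le C\,\big(\log\min\{\alpha,\log\log N\}\big)^{1/4}.$$

So the conjecture is true for every pair of finite exponents, and its strong reading is false. The case $\alpha=4$ gives one matching with $\|D\|_p\le C\min(p,n)^{1/4}$ for all $p\in[1,\infty]$. This matching attains the Ajtai–Komlós–Tusnády and Leighton–Shor bounds at once.

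We also find the exact range of exponents in Shor's theorem.

**Theorem 2.** *For each $b\in[1,2)$, with probability tending to $1$ some matching satisfies $\|D^2\|_\infty\le C$ and $\|D^1\|_{\psi_b}\le C(b)$.*

By Theorem 1 this is false for $b=2$.

### Context and method

Our starting point was the critical problem of Goldman and Trevisan [7]: matching on the line with cost $|x-y|^{1/2}$, which they compare with the planar problem. On the line, the contributions of the scales simply add. Indeed, sums $\sum_I\pm|I|^{1/2}\Lambda_I$ of dyadic tent functions are uniformly $\frac12$-Hölder. Testing with them gives expected cost at least $c\sqrt N\log N$ for uniform points, so the normalization $\sqrt{N\log N}$ proposed in [7] is too small.

In the plane the scales add like martingale increments, and the question is how well this martingale can be steered. A martingale control problem with Bellman operator $\sqrt{\det \nabla^2V}$ appears in [3], as a limit for fixed $p$. We need a non-asymptotic version, valid down to probabilities below $1/N$.

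We obtain it from Föllmer's drift (see [8]) with an adaptively chosen covariance, as in Eldan's stochastic localization [6]. At each scale we may choose the shape, but not the area, of an ellipse containing the next increment (Sections 2–3). An explicit potential tells us which shape to choose (Sections 4–5). The lower bound tests an arbitrary matching against a dual martingale (Section 6).

**Conventions.** Constants $c,C$ are universal, and $N$ is large. The closed unit disc is $\mathbb D$. For a positive definite $2\times2$ matrix $A$, let $\gamma_A$ be the centred Gaussian density with covariance $A$, and put $\|x\|_A=|A^{-1/2}x|$ and $\operatorname{ar}A=\sqrt{\det A}$.

We use Talagrand's concentration inequality [12, 4] in the following form. Let $\xi_i$ be i.i.d. centred vectors in a separable Hilbert space, with $\|\xi_i\|\le b$ and $\mathbb E\langle\xi_i,e\rangle^2\le\sigma^2$ for all unit vectors $e$. Then
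$$\mathbb P\Big(\Big\|\sum_{i\le N}\xi_i\Big\|>C\big(\sqrt{N\,\mathbb E\|\xi_1\|^2}+\sigma\sqrt{Nt}+bt\big)\Big)\le e^{-t}.\tag{1.1}$$

## 2. Fluctuations along chains of ellipses

The *folding map* $x\mapsto(\operatorname{dist}(x^1,2\mathbb Z),\operatorname{dist}(x^2,2\mathbb Z))$ sends $\mathbb R^2$ onto $[0,1]^2$ and is $1$-Lipschitz in each coordinate. We extend functions from the square to $\mathbb R^2$ by composing with it.

Divide the square into a grid of mesh $h$, where $1/h=\lfloor\sqrt{N/(100n)}\rfloor$. Let $\varphi_x$ be the uniform density on the grid square containing $x$. Put
$$f=\frac1N\sum_i\varphi_{X_i},\qquad \rho(\cdot,A)=f*\gamma_A,\qquad W(y,B)=N\int_{\mathbb R^2}(\rho(x,B)-1)^2e^{-\|x-y\|_B}\,dx .$$
Note that $W(y,B)\le e^{\|y-y'\|_B}W(y',B)$.

Suppose $2B\le A\le10^6B$. The identity $\rho(\cdot,A)-1=(\rho(\cdot,B)-1)*\gamma_{A-B}$ and Cauchy–Schwarz give, at the point $(y,A)$,
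$$|\rho-1|+|A^{1/2}\nabla\rho|+|A^{1/2}\nabla^2\rho\,A^{1/2}|\le C\sqrt{\frac{W(y,B)}{N\operatorname{ar}A}}.\tag{2.1}$$

Let $\mathbb H$ be the set of positive definite matrices of determinant $1$, with the distance
$$\delta(\Sigma,\Sigma')=\min\{t:e^{-t}\Sigma\le\Sigma'\le e^t\Sigma\}.$$
This is the hyperbolic plane. Fix a maximal $1$-separated set $\mathcal N\subset\mathbb H$ containing $I$. A ball of radius $t$ contains at most $Ce^{Ct}$ of its points.

Let $T=\lceil3n\rceil$. A *cell* of generation $k\in\{0,\dots,T-1\}$ and shape $\hat\Sigma\in\mathcal N$ is a pair $(y,B)$ with
$$B=\tfrac16\,128^{-k-1}\hat\Sigma\le I,\qquad y\in B^{1/2}\mathbb Z^2.$$
A *chain* consists of one cell $(y_k,B_k)$ of each generation, such that
$$\delta(\hat\Sigma_{k-1},\hat\Sigma_k)\le7,\qquad\sum_k\|y_k-y_{k-1}\|_{B_k}\le K_0n.$$
Here $\hat\Sigma_{-1}=I$, $y_{-1}=0$, and $K_0$ is a large universal constant fixed in Section 3.

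Finally, let $W^*(x)$ be the supremum of $W(y,B)$ over all matrices $B$ of cells with $\delta(\hat\Sigma,I)\le n^{1/4}$, and all $y\in\mathbb R^2$ with $\|y-x\|_B\le n$. This function is $2\mathbb Z^2$-periodic.

**Lemma 3.** *With probability tending to $1$:*

1. *$1/2\le f\le3/2$;*
2. *$\sum_kW(y_k,B_k)\le Cn$ for every chain;*
3. *$|\{x\in[-1,1]^2:W^*(x)>CP\}|\le e^{-P}$ for all $P\in[\sqrt n,3n]$.*

*Proof.* Part 1 is Chernoff's bound, since $Nh^2\ge100n$.

Fix cells $(y_k,B_k)$ of distinct generations $k\in\mathcal I$. Define
$$\mathcal T:L^2([0,1]^2)\to\bigoplus_{k\in\mathcal I}L^2\big(\mathbb R^2,e^{-\|x-y_k\|_{B_k}}dx\big),\qquad\mathcal Tg=(g*\gamma_{B_k})_k .$$
Let $e_k$ be the function on the square obtained by summing $(\operatorname{ar}B_k)^{-1/2}e^{-\|x-y_k\|_{B_k}/2}$ over the preimages under folding. Minkowski's inequality gives $\|(\mathcal Tg)_k\|\le C\langle|g|,e_k\rangle$.

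We have $\|e_k\|_1\le C(\operatorname{ar}B_k)^{1/2}$. Since $B_k\le I$, we also have $\|e_k\|_\infty\le C(\operatorname{ar}B_k)^{-1/2}$. Hence $\langle e_k,e_l\rangle\le C\,128^{-|k-l|/2}$, and Schur's test gives $\|\mathcal T\|\le C$.

Apply (1.1) to $\xi_i=\mathcal T(\varphi_{X_i}-1)$. We may take $b=C/h$. By Jensen's inequality, $\mathbb E\langle\varphi_{X_1},g\rangle^2\le\|g\|_2^2$ for every $g$. Therefore $\sigma\le C$ and $\mathbb E\|\xi_1\|^2\le C|\mathcal I|$. We obtain
$$\mathbb P\Big(\sum_{k\in\mathcal I}W(y_k,B_k)>C\big(|\mathcal I|+t+t^2/n\big)\Big)\le e^{-t}.\tag{2.2}$$

Since $\sum_{y\in B^{1/2}\mathbb Z^2}e^{-\|y-y'\|_B}\le C$ for all $y'$, there are at most $e^{K_0n}C^T$ chains. Part 2 follows from (2.2) and a union bound.

For fixed $x$, $W^*(x)$ is at most $e$ times the maximum of $W$ over $e^{Cn^{1/4}}$ cells. So (2.2) with $|\mathcal I|=1$ gives $\mathbb P(W^*(x)>CP)\le e^{-3P}$ for $\sqrt n\le P\le4n$. Integrate in $x$, apply Markov's inequality, and sum over integers $P$. This proves part 3. ∎

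Until Section 6 we fix a sample satisfying Lemma 3. All further randomness is auxiliary.

## 3. A coupling with adjustable shapes

Put $\theta=1/8$. At each time $k=0,\dots,T-1$, a *strategy* chooses a *target* $S_k\in\mathbb H$ with $S_k\le n^4I$, as a measurable function of the past. The actual shapes follow the targets with a lag:
$$\Sigma_{-1}=I,\qquad\Sigma_k=\theta^2\Sigma_{k-1}+\varepsilon_kS_k.\tag{3.1}$$
Here $\varepsilon_k\in(0,1)$ is the unique number for which $\det\Sigma_k=1$.

**Proposition 4.** *For every strategy there is a filtered probability space, with probability $Q$, carrying a continuous planar martingale $(M_t)_{t\le T}$ with $M_0=0$ and $\mathcal F_{k+1}$-measurable variables $G_k\ge0$, such that*
$$M_{k+1}-M_k\in G_k\Sigma_k^{1/2}\mathbb D,\qquad\langle M\rangle_{k+1}-\langle M\rangle_k\le G_k^2\Sigma_k.\tag{3.2}$$
*The target $S_k$ may depend on $(M_j)_{j\le k}$ and $(G_j)_{j<k}$. With $G_*=\max_kG_k$,*
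$$Q\Big(\sum_kG_k^2>1\Big)\le Ce^{-3n},\qquad Q(G_*^2>P/n)\le Ce^{-P}\quad(\sqrt n\le P\le3n).\tag{3.3}$$
*The space also carries a coupling $(X,X')$ of $\frac1N\sum\delta_{X_i}$ with Lebesgue measure such that, outside an event of probability $Ce^{-3n}$,*
$$\sqrt{N/n}\,|X^j-X'^j|\le C(1+|M_T^j|),\qquad j=1,2.\tag{3.4}$$

*Proof.* **Construction.** Since $\Sigma_k\ge\Sigma_{k-1}/64$ and the determinants agree, also $\Sigma_k\le64\Sigma_{k-1}$. Put $A_k=128^{-k}\Sigma_{k-1}$, so that $A_0=I$ and
$$2^{-13}A_k\le A_{k+1}\le A_k/2.$$
Interpolate linearly to define $A_t$, and let $C_t=-\dot A_t$. On $(k,k+1)$, both $A_t$ and $C_t$ are known at time $k$ and are comparable to $(\operatorname{ar}A_t)\Sigma_k$.

Under a probability $Q_0$, take independently a uniform point $x_0\in[-1,1]^2$, a planar Brownian motion $w$, and standard Gaussian vectors $\zeta,\zeta'$. Let $\mathcal F_t=\sigma(x_0,w_s:s\le t)$, and define
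$$dx_t=C_t^{1/2}dw_t,\qquad U=x_T+A_T^{1/2}\zeta .$$
For each $\xi$, the process $\exp(i\xi\cdot x_t-\xi\cdot A_t\xi/2)$ is a bounded martingale. Hence, given $\mathcal F_t$, the law of $U$ is Gaussian with mean $x_t$ and covariance $A_t$. In particular $U$ is uniform modulo $2\mathbb Z^2$.

Let $dQ=f(U)\,dQ_0$. Then $Q\le\frac32Q_0$, the density process is $\rho(x_t,A_t)$, and under $Q$ the folded point $U$ has density $f$. Put
$$v_t=\nabla\log\rho(x_t,A_t),\qquad\tilde x_t=x_t-\int_0^tC_sv_s\,ds,\qquad V=\tilde x_T+A_T^{1/2}\zeta'.$$
By Girsanov's theorem, $d\tilde x_t=C_t^{1/2}d\tilde w_t$ for a $Q$-Brownian motion $\tilde w$. The same characteristic function argument shows that, given $x_0$, the $Q$-law of $V$ is Gaussian with mean $x_0$ and covariance $I$. As $x_0$ has $Q$-density $\rho(\cdot,I)/4$, the folded point $V$ has density $\rho(\cdot,2I)$.

The process $\nabla\rho(x_t,A_t)$ is a bounded $Q_0$-martingale. So $v$ is a $Q$-martingale, and $dv_t=\nabla^2\log\rho\;d\tilde x_t$. Set
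$$\widetilde M_t=\int_0^tA_s\,dv_s=A_tv_t-v_0+\int_0^tC_sv_s\,ds.\tag{3.5}$$
Then
$$U-V=\widetilde M_T+v_0-A_Tv_T+A_T^{1/2}(\zeta-\zeta').\tag{3.6}$$

**Increments.** Choose $\hat\Sigma_k\in\mathcal N$ within distance $1$ of $\Sigma_k$, and let $B_k=128^{-k-1}\hat\Sigma_k/6$. Then $2B_k\le A_t\le10^6B_k$ on $[k,k+1]$. Let
$$W_k=\max_{t\in[k,k+1]}W(x_t,B_k).$$
By Lemma 3(1), $\rho\ge1/2$ and $|A^{1/2}\nabla\rho|\le C$. So (2.1) gives, on $[k,k+1]$,
$$|A_t^{1/2}v_t|+|A_t^{1/2}\nabla^2\log\rho\,A_t^{1/2}|\le C\sqrt{W_k/(N\operatorname{ar}A_t)}.$$
The two expressions in (3.5) now yield
$$\|\widetilde M_{k+1}-\widetilde M_k\|_{\Sigma_k}\le C\sqrt{W_k/N},\qquad\langle\widetilde M\rangle_{k+1}-\langle\widetilde M\rangle_k\le C(W_k/N)\Sigma_k.$$
Thus (3.2) holds for $G_k=c_1\sqrt{W_k/n}$ and $M=c_2\sqrt{N/n}\,\widetilde M$, provided $c_2/c_1$ is small. Both $M$ and $G$ are defined pathwise, so the whole construction is well defined by induction on $k$.

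**Sizes.** Let $\omega_k=\max_{t\in[k,k+1]}|w_t-w_k|$. Outside an event of probability $Ce^{-3n}$,
$$\sum_k\omega_k\le Cn,\qquad\max_k\omega_k+|\zeta|+|\zeta'|\le C\sqrt n.$$
Assume these bounds. Round the point $x_t$ attaining $W_k$ to a point $y_k\in B_k^{1/2}\mathbb Z^2$. Then $\|y_k-y_{k-1}\|_{B_k}\le C(1+\omega_k+\omega_{k-1})$, with $\omega_{-1}=0$. If $K_0$ is large enough, these cells form a chain, and so $\sum_kW_k\le Cn$.

Since $A_k$ decays geometrically, $\|x_t-U\|_{B_k}\le C\sqrt n$ on $[k,k+1]$. Also $\delta(\Sigma_k,I)\le C\log n$. Hence $\max_kW_k\le W^*(U)$. By Lemma 3(3), we get (3.3) for small $c_1$.

Every point of $[-1,1]^2$ can be rounded to a chain all of whose shapes equal $I$. So (2.1) gives
$$|v_0|+\|\rho(\cdot,2I)-1\|_\infty\le C\sqrt{n/N}.$$
The last two terms of (3.6) are $O(\sqrt n/N)$, because $A_T\le N^{-2}I$.

It remains to attach the two ends. The empirical measure is coupled to $f$ within distance $Ch$. The density $\rho(\cdot,2I)$ is sent to Lebesgue measure by its marginal and conditional distribution functions, and this map moves points by at most $C\|\rho(\cdot,2I)-1\|_\infty$. Gluing these couplings to the folded pair $(U,V)$ proves (3.4). ∎

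## 4. Steering the martingale

### The potential

Fix $a\ge4$, and put
$$\beta=1/a,\qquad\gamma=1/2-\beta,\qquad\mu=\log a,\qquad F(u)=\beta(e^{\mu u^2}-1).$$
For $z\in\mathbb R^2$ and $r\in[1,2]$, define the *level* $p=e^\ell$ by
$$F(u)+w^2+\frac1p=r,\qquad u=p^{-\gamma}z^1,\quad w=p^{-\beta}z^2.\tag{4.1}$$
As a function of $\ell$, the left side decreases from $\infty$ to $0$, with derivative $-s$, where
$$s=\gamma uF'(u)+2\beta w^2+1/p>0.$$
So $p(z,r)$ is well defined and smooth, $\partial_r\ell=-1/s$, and $p(0,1)=1$. Moreover $p\ge1/2$ and $|u|,|w|\le2$.

With differentials taken in $z$ at fixed $r$, define the quadratic forms
$$H=\mu s\,du^2+dw^2+s\,d\ell^2,\qquad q=H+ps\,d\ell^2 .$$

**Lemma 5.** *We have $2\beta\le s\le C\mu$. Moreover, for a universal $C_1$:*

1. *$|\nabla_z^2\ell\,(\xi,\xi')|\le Cs^{-1}\sqrt{H(\xi)H(\xi')}$;*
2. *$\det q\le C\mu$, and $H(\xi)\ge c\big(\beta p^{-2\gamma}(\xi^1)^2+p^{-2\beta}(\xi^2)^2\big)$;*
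3. *$|\partial_rd\ell(\xi)|\le a^{C_1}\sqrt{H(\xi)}$;*
4. *if $\sqrt{H_{z,r}(z'-z)}+|r'-r|\le a^{-C_1}$, then $p$, $s$ and $H$ at $(z',r')$ are within a factor $2$ of their values at $(z,r)$.*

*Proof.* We have $F'=2\mu u(\beta+F)$, $uF'\ge2F$ and $F\le2$. These give $2\beta r\le s\le C\mu$ and $\beta+F+uF'\le Cs$. Consequently
$$F''=2\mu(\beta+F+uF')\le C\mu s,\qquad F'^2=2\mu(\beta+F)uF'\le C\mu s\min(s,1).\tag{4.2}$$

Differentiating (4.1) twice along a straight line in $z$ gives
$$s\ddot\ell=F''\dot u^2+2\dot w^2-2\gamma F'\dot u\dot\ell-4\beta w\dot w\dot\ell+\big(p^{-1}-\gamma^2uF'-2\beta^2w^2\big)\dot\ell^2 .$$
By (4.2), each term is at most $CH$ in absolute value. This proves part 1.

Put $e_1=p^{-\gamma}dz^1$ and $e_2=p^{-\beta}dz^2$, so that $e_1\wedge e_2=p^{-1/2}dz^1\wedge dz^2$. Then
$$s\,d\ell=F'e_1+2we_2,\qquad du=e_1-\gamma u\,d\ell,\qquad dw=e_2-\beta w\,d\ell.\tag{4.3}$$
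The last two identities give $\beta e_1^2+e_2^2\le CH$. Relative to $e_1\wedge e_2$, the forms $du\wedge dw$, $du\wedge d\ell$ and $dw\wedge d\ell$ equal $1/(ps)$, $2w/s$ and $-F'/s$. By the Cauchy–Binet formula, (4.2) and $ps\ge1$,
$$p\det q=\frac{\mu}{p^2s}+4\mu(1+p)w^2+(1+p)\frac{F'^2}{s}\le C\mu p .$$
This proves part 2.

For parts 3 and 4, fix $p_0=p(z,r)$ and use the coordinates $(p_0^{-\gamma}z^1,p_0^{-\beta}z^2,r)$. Work on the region $|\log(p/p_0)|\le1$. There, (4.2), (4.3) and $\partial_r\ell=-1/s$ show that all first and second derivatives of $u,w,\ell$ are bounded by $a^C$. So $\ell$, $s$ and the coefficients of $H$ have gradients bounded by $a^C$. In these coordinates $s\ge2/a$ and $H\ge(c/a)I$. Both claims follow for large $C_1$. ∎

### Rounds

Our strategies consist of successive *rounds*. Each round chooses the targets during an interval of steps that begins at an integer stopping time. The share of a round in the shape and in the martingale is
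$$\Sigma'_k=\sum_{j\le k,\ j\text{ in the round}}\theta^{2(k-j)}\varepsilon_jS_j,\qquad dM'_t=\Sigma_k'\Sigma_k^{-1}dM_t\quad(k\le t\le k+1),$$
with $M'_0=0$. Since $\Sigma'_k\le\Sigma_k$, the bounds (3.2) hold for $(M',\Sigma')$.

By (3.1), $M$ is the sum of the shares of all rounds and of a term arising from $\theta^{2k+2}I$. This last term has norm at most $G_*$.

A round has three parameters: an exponent $a\in[4,\log n]$, a cap $\bar p\in[1,3n]$, and a diagonal matrix $R\in\mathbb H$ with $R\le nI$. We first describe it for $R=I$, counting time from its start.

Let $\kappa$ be a small and $C_0$ a large universal constant. Put $\eta=a^{-C_0}$ and $L=C\mu^{1/4}/\kappa$, with $C$ chosen so that $\sqrt{\det q}\le\kappa^2L^2$. Define
$$z_t=M'_t/L,\qquad\Gamma_k=\max(G_k,\Gamma_{k-1}/2),\qquad r_{k+1}=r_k+\Gamma_k^2/2,$$
with $\Gamma_{-1}=0$ and $r_0=1$. A subscript $k$ on $p,s,\ell,H,q$ denotes evaluation at $(z_k,r_k)$. The round chooses the targets
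$$S_k=\sqrt{\det q_k}\;q_k^{-1}.$$

Let $\sigma$ be the first $k$ at which the terminal time is reached or
$$p_k>\bar p,\qquad\text{or}\qquad G_k>\eta,\qquad\text{or}\qquad\sum_{j\le k}G_j^2>1.$$
The round contains the steps $k\le\sigma$. The event $\{k\le\sigma\}$ is known at time $k$, and the next round, if any, starts at $\sigma+1$. Since $\sum\Gamma_j^2\le\frac43\sum G_j^2$, we have $r_k\le2$ for $k\le\sigma$.

For general $R$, apply this rule to $R^{-1}M'$ and use the targets $RS_kR$.

**Lemma 6.** *The highest level $p^*=\max_{k\le\sigma}p_k$ satisfies $p^*\le2\bar p$ and $Q(p^*>P)\le e^{1-P}$. The targets are at most $n^4I$. The terminal value $(x,y)=R^{-1}M'_T$ satisfies*
$$|x|\le C\mu^{1/4}(p^*)^{\gamma}(1+\sqrt a\,G_*),\qquad|y|\le C\mu^{1/4}(p^*)^\beta(1+G_*).\tag{4.4}$$

*Proof.* By a linear change of variables we may take $R=I$. Let $\mathcal E_k=L^{-1}(\Sigma_k')^{1/2}\mathbb D$, so that $\Delta z_k:=z_{k+1}-z_k\in G_k\mathcal E_k$. During the round, comparing support functions gives
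$$\mathcal E_k\subset\theta\mathcal E_{k-1}+\kappa\{q_k\le1\},\qquad\mathcal E_{-1}=\{0\}.\tag{4.5}$$

**Step 1: the lag.** We claim that, for every step $k$ of the round and every $\xi\in\mathcal E_k$,
$$\sqrt{H_k(\xi)}\le2\kappa,\qquad|d\ell_k(\xi)|\le\frac{2\kappa}{\sqrt{p_ks_k}}+\frac{\kappa\Gamma_{k-1}}{s_k}.\tag{4.6}$$
For $k=0$ this follows from (4.5).

Assume (4.6) for some $k<\sigma$, so that $\Gamma_k\le\eta$. By Lemma 5(4), the quantities $p,s,H$ stay within a factor $2$ of $p_k,s_k,H_k$ along the path
$$(z_k,r_k)\to(z_{k+1},r_k)\to(z_{k+1},r_{k+1}).$$
As $2\sqrt2\,\theta+1\le2$, the first bound at time $k+1$ follows from (4.5).

For $\xi\in\mathcal E_k$, Lemma 5(1) and (3) give
$$|d\ell_{k+1}(\xi)-d\ell_k(\xi)|\le C\kappa^2G_k/s_k+Ca^{C_1}\kappa\Gamma_k^2\le\kappa\Gamma_k/s_k,$$
provided $\kappa$ is small and $C_0$ is large. Using (4.5) and $\Gamma_{k-1}\le2\Gamma_k$, we find that on $\mathcal E_{k+1}$
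$$|d\ell_{k+1}|\le\frac{(4\theta+1)\kappa}{\sqrt{p_{k+1}s_{k+1}}}+\frac{6\theta\kappa\Gamma_k}{s_{k+1}}.$$
This proves (4.6). We have also shown that $p_{k+1}\le2p_k$ for $k<\sigma$, whence $p^*\le2\bar p$.

**Step 2: the level.** Put $\lambda=p/s$. Then $\partial_rp=-\lambda$ and $|\nabla_z^2p|\le C\lambda H$. Taylor's formula along the same path gives, for $k<\sigma$,
$$p_{k+1}-p_k\le p_k\,d\ell_k(\Delta z_k)+C\kappa^2\lambda_kG_k^2-\tfrac18\lambda_k\Gamma_k^2\le p_k\,d\ell_k(\Delta z_k)-\tfrac1{10}\lambda_k\Gamma_k^2.\tag{4.7}$$
By (4.6), $|p_kd\ell_k|\le\kappa(2\sqrt{\lambda_k}+\lambda_k\Gamma_{k-1})$ on $\mathcal E_k$.

Call step $k$ *calm* if $\lambda_k\Gamma_{k-1}^2\le1$. This is known at time $k$. If a step $k<\sigma$ is not calm, then $|p_kd\ell_k(\Delta z_k)|\le6\kappa\lambda_k\Gamma_k^2$, and (4.7) gives $p_{k+1}\le p_k$.

Let $Z$ be the continuous local martingale with $Z_0=0$, with $dZ_t=p_k\,d\ell_k(dz_t)$ during the calm steps of the round, and constant otherwise. In a calm step, its quadratic variation increases by at most $9\kappa^2\lambda_kG_k^2\le\lambda_k\Gamma_k^2/5$. Summing over the steps, we get
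$$p_k\le1+Z_k-\tfrac12\langle Z\rangle_k\qquad(k\le\sigma).$$
The maximal inequality for the supermartingale $\exp(Z-\langle Z\rangle/2)$ gives $Q(p^*>P)\le e^{1-P}$.

**Step 3: the terminal value.** By (4.1), $|z_\sigma^1|\le2p_\sigma^\gamma$ and $|z_\sigma^2|\le2p_\sigma^\beta$. If $\sigma$ precedes the terminal time, then $\mathcal E_k=\theta^{k-\sigma}\mathcal E_\sigma$ for $k\ge\sigma$. So the remaining displacement of $z$ lies in $2G_*\mathcal E_\sigma$. By (4.6) and Lemma 5(2), the points of $\mathcal E_\sigma$ satisfy $|\xi^1|\le C\sqrt a\,p_\sigma^\gamma$ and $|\xi^2|\le Cp_\sigma^\beta$. This proves (4.4).

Finally, Lemma 5(2) and $p_k\le6n$ give $S_k\le n^2I$. For general $R$ this yields $RS_kR\le n^4I$. ∎

## 5. Proof of the upper bounds

**Lemma 7 (rounding).** *Suppose a coupling of the two empirical measures has normalized displacement $D$, and that some event $E$ satisfies $Q(E^c)\le1/(8N)$ and $\|D^j1_E\|_{\psi_{a_j}}\le K_j$ for $j=1,2$, where $a_j\in[1,\infty]$. Then some matching satisfies $\|D^j\|_{\psi_{a_j}}\le4K_j$ for $j=1,2$.*

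*Proof.* Call a pair of indices *good* if $E$ has conditional probability at least $1/2$ given that pair. The other pairs have total mass at most $1/(4N)$.

By Birkhoff's theorem, the coupling is the average of a random permutation. With probability at least $3/4$, this permutation uses only good pairs. Summed over the finite exponents $a_j$, the expectation of $\exp((|D^j|/K_j)^{a_j})$ over good pairs is at most $8$. By Markov's inequality, some permutation uses only good pairs and has these averages at most $16$.

Jensen's inequality finishes the proof for finite exponents, since $16^{1/4}=2$. If $a_j=\infty$, every good pair satisfies $|D^j|\le K_j$. ∎

We glue the coupling of Proposition 4 to a coupling of Lebesgue measure with the points $Y_i$. The latter comes either from even spreading or from the same construction applied to the second sample. By (3.4) and Lemma 7, it then suffices to bound the Orlicz norms of $M_T^j1_E$ for some event $E$ with $Q(E^c)=o(1/N)$.

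For $1\le P\le3n$ let
$$E_P=\Big\{\sum_kG_k^2\le1,\quad G_*^2\le\max(P,\sqrt n)/n,\quad p^*\le P\text{ in every round}\Big\}.$$
On $E_P$, a round with $\bar p\le n/a^2$ satisfies
$$|x|\le C\mu^{1/4}P^{1/2-1/a},\qquad|y|\le C\mu^{1/4}\min(P,\bar p)^{1/a}.\tag{5.1}$$
This follows from (4.4). Indeed, if $P\le\sqrt n$, then $\sqrt a\,G_*\le1$. Otherwise $G_*\le2(P/n)^\gamma$ and $\sqrt a\,(p^*/n)^\gamma\le2$.

### The upper bound in Theorem 1

On $N$ points, $\|Z\|_\infty\le(\log2N)^{1/a}\|Z\|_{\psi_a}$. Also $\|Z\|_{\psi_a}\le C\|Z\|_{\psi_b}$ for $2\le a\le b$. Hence $L_N(\alpha)\le CL_N(\log n)$ for $\alpha\ge\log n$, and we may assume $\alpha\le\log n$. Put $\Lambda=(\log\alpha)^{1/4}$.

We use three rounds $i=0,1,2$, with
$$a_0=\alpha,\qquad a_{i+1}=\max(4,\log a_i),\qquad R_i=\operatorname{diag}\big(n^{1/a_i-1/\alpha},\,n^{1/\alpha-1/a_i}\big).$$
Rounds $0$ and $1$ have cap $n/a_i^2$. Round $2$ has cap $3n$, and is run with $(\eta M,\eta G)$ in place of $(M,G)$, where $\eta=a_2^{-C_0}$. Any remaining targets are set to $I$. By (3.3) and Lemma 6, $Q(E_P^c)\le Ce^{-P}$.

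Work on $E_P$. If round $2$ starts, it lasts until time $T$. By (4.4), it satisfies (5.1) with an extra factor $a_2^{C_0}$.

A round $i\ge1$ starts only if round $i-1$ exceeded its cap or met a step with $G_k>a_{i-1}^{-C_0}$. Either case forces $P\ge n\,a_{i-1}^{-2C_0}$. Since $0\le1/a_i-1/\alpha\le1/\log a_{i-1}$, it follows that
$$1/3\le(n/P)^{1/a_i-1/\alpha}\le e^{2C_0}.$$
Thus $R_i\operatorname{diag}(P^{1/2-1/a_i},P^{1/a_i})$ is comparable to $\operatorname{diag}(P^{1/\alpha^*},P^{1/\alpha})$ for every round that starts.

As $a_2\le4+\log\log\alpha$, we have $a_2^{C_0}(\log a_2)^{1/4}\le C\Lambda$. Adding the shares of the rounds gives
$$|M_T^1|\le C\Lambda P^{1/\alpha^*},\qquad|M_T^2|\le C\Lambda P^{1/\alpha}\qquad\text{on }E_P .$$
Take $E=E_{3n}$ and integrate these tail bounds. We get
$$\|M_T^11_E\|_{\psi_{\alpha^*}}+\|M_T^21_E\|_{\psi_\alpha}\le C\Lambda.$$
The event of Lemma 3 does not depend on $\alpha$, so the upper bound holds for all $\alpha$ simultaneously. ∎

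### Proof of Theorem 2

First run preliminary rounds $i=2,3,\dots$, for as long as $2^i\le\frac12\log n$, with
$$a=2^i,\qquad\bar p=e^a,\qquad R=\operatorname{diag}(i^2,i^{-2}).$$
Then run the three rounds above for $\alpha=\log n$, with each $R_i$ multiplied by $\operatorname{diag}(\Lambda,\Lambda^{-1})$.

Assume the two conditions on $G$ in $E_P$. A preliminary round with $p^*\le P\le\bar p$ then lasts until time $T$, because $P\le\sqrt n$ and so $G_*\le n^{-1/4}\le\eta$. To ensure $E_P$, we therefore need only control the preliminary rounds with $\bar p<P$ and at most three further rounds. Hence $Q(E_P^c)\le Ce^{-P/2}$.

On $E_P$, the last three rounds are reached only if $P\ge n^{1/4}$, in which case $\Lambda^2\le C\log P$. By (5.1) and the preceding proof, on $E_P$ we have
$$|M_T^2|\le C\sum_ii^{-7/4}+C(3n)^{1/\log n}\le C,\qquad|M_T^1|\le C\sqrt P\log(2P).$$
Since $\sqrt P\log(2P)\le C(b)P^{1/b}$ for $b<2$, we conclude as before, with $E=E_{3n}$. ∎

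## 6. The lower bound

In this section the $Y_i$ are arbitrary deterministic points. A random second sample is handled by conditioning. We write $\mathbf E$ for expectation over a uniform index $i$ and any auxiliary randomness.

For $t\in[0,2]$, a *$t$-square* is a dyadic square of side $d_t=2^{-\lfloor tn/10\rfloor}\ge N^{-1/7}$. By Chernoff's bound, we may assume that each such square $S$ contains $(1+O(N^{-1/10}))N|S|$ of the points $X_i$. Let $\bar D_t$ be the conditional expectation of $D$ given the $t$-square containing $X_i$.

We first localize the Ajtai–Komlós–Tusnády lower bound and make it affine invariant. The stopped test function comes from [1]; see also [13, Chapter 4].

**Lemma 8.** *Fix $t\ge0$ and $\tau\ge n^{-1/2}$ with $t+\tau\le2$. Fix vectors $u,w$ of length at most $n$ with $|\det(u,w)|=1$. With probability at least $1-e^{-c\sqrt n}$, all $t$-squares $S$, except for a family of total area at most $e^{-c\sqrt n}$, have the following property. For every matching with $\|D\|_\infty\le n$, the increment $\Delta=\bar D_{t+\tau}-\bar D_t$ satisfies*
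$$\mathbf E\big[\,|u\cdot\Delta|+|w\cdot\Delta|\ \big|\ S\,\big]\ge c\sqrt\tau .$$

*Proof.* Use the area-preserving coordinates $(u\cdot x,w\cdot x)$, and let $K=\lfloor\tau n/40\rfloor$. A *tile* of generation $k$ is a dyadic square of side $2^{-k}d_t$ in these coordinates. Let $S'$ be the union of the tiles of generation $K$ contained in $S$. These have Euclidean diameter at most $Cn2^{-K}d_t$, so $|S'|\ge|S|/2$. We use the tiles $\Pi\subset S'$ of generations $K<k\le2K$.

**Active tiles.** Fix a nonzero $\phi\in C_c^\infty((0,1)^2)$, let $\phi_\Pi$ be its rescaled copy on $\Pi$, and put
$$\xi_\Pi=(N|\Pi|)^{-1/2}\sum_i\big(\phi_\Pi(Y_i)-\phi_\Pi(X_i)\big).$$
By the Berry–Esseen theorem, $\mathbb P(|\xi_\Pi|\le2c_0)\le1/4$ for a small universal $c_0$, whatever the $Y_i$. Call $\Pi$ *active* if $|\xi_\Pi|\ge c_0$.

Take a Lipschitz function $\chi$ with $1_{\{|x|\ge2c_0\}}\le\chi\le1_{\{|x|\ge c_0\}}$, and consider $\sum\chi(\xi_\Pi)$ over one generation. Resampling one $X_i$ changes this sum by at most $C(N|\Pi|)^{-1/2}$, and only if the old or the new point lies in $S'$. By the Efron–Stein inequality, its variance is at most $C$ times the number of tiles.

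So, with probability at least $1-CK4^{-K}$, at least half of the tiles of every generation are active. The squares $S$ for which this fails form the exceptional family. Markov's inequality bounds their total area. Fix any other square $S$.

**The test function.** Let $g_k$ be the sum of $\operatorname{sign}(\xi_\Pi)|\Pi|^{1/2}\phi_\Pi$ over the tiles of generations $K+1,\dots,k$. In the new coordinates, $|\nabla^2g_k|\le C2^k/d_t$.

Let $V_k$ be the average of $\nabla g_{k-1}$ over each tile of generation $k$. Then $|V_k-\nabla g_{k-1}|\le C$. As $\int\nabla\phi_\Pi=0$, the sequence $(V_k)$ is a martingale on $S'$, with bounded increments and $V_{K+1}=0$. By Doob's inequality, $\max_k|V_k|\le C_2\sqrt K$ on nine tenths of $S'$, for a universal $C_2$.

Delete from $g_{2K}$ the term of each tile of generation $k$ on which $\max_{j\le k}|V_j|>C_2\sqrt K$. The resulting function $g$ has gradient at most $C\sqrt K$ in the new coordinates. In each generation, at least two fifths of the tiles are both active and retained. Hence
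$$\sum_i\big(g(Y_{\pi(i)})-g(X_i)\big)\ge cK\sqrt N|S|.\tag{6.1}$$

**Linearization.** In the original coordinates, $\nabla g$ is a combination of $u$ and $w$ with coefficients at most $C\sqrt K$, and
$$|\nabla^2g|\le Cn^24^{-K}/d_{t+\tau}.$$
The total Taylor error in (6.1) is therefore at most $Cn^5N^{1/7}$. This is negligible, because $\sqrt N|S|\ge N^{3/14}$.

Let $\Xi$ be the average of $\nabla g$ over the $(t+\tau)$-square containing $X_i$. Then $|\Xi-\nabla g(X_i)|\le Cn^24^{-K}$, and (6.1) gives
$$\mathbf E[\Xi\cdot D\mid S]\ge cK/\sqrt n.$$
Since $\int_S\nabla g=0$, our assumption on the counts gives $|\mathbf E[\Xi\mid S]|\le Cn^2N^{-1/10}$. Hence also $\mathbf E[\Xi\cdot\Delta\mid S]\ge cK/\sqrt n$. Finally,
$$|\Xi\cdot\Delta|\le C\sqrt K\,(|u\cdot\Delta|+|w\cdot\Delta|),$$
and $\sqrt{K/n}\ge c\sqrt\tau$. ∎

### The lower bound in Theorem 1

Suppose a matching satisfies $\|D^1\|_{\psi_{\alpha^*}},\|D^2\|_{\psi_\alpha}\le L$. We may assume $L\le\log n$, so that $\|D\|_\infty\le n$. Lemma 8 with $t=0$, $\tau=1$ and the standard basis gives $L\ge c$. We may therefore assume that $\min(\alpha,\log n)$ is large. Put
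$$J=\lfloor\min(\alpha,\log n)/10\rfloor,\qquad m=\lfloor\log(J/10)\rfloor\ge1.$$
We show that $L\ge cm^{1/4}$.

**Step 1: a dual martingale.** The process has stages $j=1,\dots,J$, and stage $j$ has $m4^j$ steps. The total number of steps is $k_*<2m4^J\le n^{1/4}$.

The state is a pair $(v,y)$. Initially $v=1$, and $y$ is reset to $1$ at the start of each stage. Each step has an independent uniform label $(\iota,\epsilon)\in\{1,2\}\times\{\pm1\}$. In stage $j$:

* if $\iota=1$, multiply $v$ by $1+\epsilon$;
* if $\iota=2$, multiply $y$ by $1+\epsilon2^{-j}$.

In stage $j$, define from the current state
$$z=\frac{2^{-j}yv}{J\sqrt m},\qquad u=(z,v),\qquad w=(2^{-j}z,0),\qquad\tau=\frac{4^{-j}y}{mJ}.$$
Step $k$ changes $(z,v)$ by $\epsilon_ke_k$, where $e_k=u_k$ if $\iota_k=1$ and $e_k=w_k$ if $\iota_k=2$. We have
$$\sqrt{\tau\,|\det(u,w)|}=m^{1/4}\tau v.\tag{6.2}$$

Let $t_k=\min(2,\sum_{l<k}\tau_l)$. Call step $k$ *admissible* if $v_k>0$, $\tau_k\ge n^{-1/2}$ and $t_k+\tau_k\le2$. We claim that
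$$\mathbf E\sum_{k\text{ admissible}}\tau_kv_k\ge3/4.\tag{6.3}$$

To see this, tilt the law of the labels by the final value of the martingale $v$. Under the tilted law $\mathbf E^*$ the labels are still independent. Moreover $\mathbf E^*y=1$ and
$$\mathbf E^*y^2\le(1+4^{-j}/2)^{m4^j}\le e^m.$$
The stages are independent. So the total duration $\Theta=\sum_k\tau_k$ has mean $1$ and variance at most $e^m/J\le1/10$. Since $\Theta\le2(\Theta-1)^2$ when $\Theta\ge2$, we get $\mathbf E^*[\Theta1_{\{\Theta\le2\}}]\ge4/5$. The steps with $\tau_k<n^{-1/2}$ contribute at most $n^{-1/4}$. This proves (6.3).

**Step 2: coupling the labels to the matching.** For each history of labels followed by an admissible step, apply Lemma 8 to $t_k$, $\tau_k$ and the vectors $u_k,w_k$ divided by $\sqrt{|\det(u_k,w_k)|}$. These vectors have length at most $(1+y)n^{1/4}\le n$, because $y\le2mJ4^J$.

There are at most $4^{k_*+1}$ histories, and at most $\log n$ values of $J$. With probability tending to $1$, all these applications succeed. The exceptional squares together then contain at most a fraction $e^{-c\sqrt n}$ of the points.

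We now generate the labels from the index $i$ and auxiliary randomness. The history before step $k$ determines $t_k$, $t_{k+1}$, $u_k$ and $w_k$. Put $\Delta_k=\bar D_{t_{k+1}}-\bar D_{t_k}$. Choose $\iota_k$ by a fresh fair coin. On each $t_k$-square $S$, let $\epsilon_k$ be the sign of $e_k\cdot\Delta_k$ minus a median of this variable on $S$. Break ties with fresh randomness so that $\epsilon_k$ is fair on $S$.

By induction, the event that a given history occurs depends only on the $t_k$-square of $X_i$ and on earlier auxiliary variables. So, given the history and $S$, the index $i$ is uniform among the points in $S$. The labels are therefore independent and uniform, as required in Step 1.

The sign $\epsilon_k$ is fair on $S$ and depends on $i$ only through the $t_{k+1}$-square. Conditionally on the history, $S$ and $\iota_k$, we thus have
$$\mathbf E[\epsilon_ke_k\cdot D]=\mathbf E[\epsilon_ke_k\cdot\Delta_k]=\mathbf E|e_k\cdot\Delta_k-\text{median}|\ge\tfrac12\mathbf E|e_k\cdot\Delta_k|.$$
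The inequality holds because $\Delta_k$ is centred on $S$. In particular, every step contributes a nonnegative amount.

Now average over $\iota_k$. By Lemma 8 and (6.2), an admissible step on a non-exceptional square contributes at least $cm^{1/4}\tau_kv_k$. Since $v_k\le2^{k_*}$, the exceptional squares change (6.3) by $o(1)$. For $Z=\sum_k\epsilon_ke_k$ we conclude that
$$\mathbf E[Z\cdot D]\ge cm^{1/4}.\tag{6.4}$$

**Step 3: an upper bound on the pairing.** If $0\le g\le2^k$ and $\mathbf Eg=1$, Jensen's inequality for the probability with density $g$ gives
$$\mathbf E[g|D^l|]\le(k+1)^{1/a}\|D^l\|_{\psi_a}\qquad(l=1,2).\tag{6.5}$$

The coordinate $Z^2$ is the final value of $v$ minus $1$. As $m\le J\le\alpha$, (6.5) gives
$$|\mathbf E[Z^2D^2]|\le2L(2m4^J)^{1/\alpha}\le CL.$$

The coordinate $Z^1$ is the sum, over the stages, of the final minus the initial value of $z$. Throughout stage $j$, the variable $yv$ has mean $1$ and is at most $2^{2m4^j-1}$. Since $\alpha^*\ge2$, (6.5) gives
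$$\mathbf E[z|D^1|]\le\frac{2^{-j}}{J\sqrt m}\,(2m4^j)^{1/2}L=\frac{\sqrt2\,L}{J}.$$
There are $2J$ such terms, so $|\mathbf E[Z^1D^1]|\le3L$.

Together with (6.4), these bounds give $L\ge cm^{1/4}$. This completes the proof of Theorem 1. ∎
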